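\documentclass{amsart}

\usepackage{amssymb}
\usepackage{eucal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Xm}{X_{mod}}
\newcommand{\Xt}{\tilde{X}}
\newcommand{\ox}{\omega_x}
\newcommand{\oy}{\omega_y}
\newcommand{\pX}{\pi_1(\X,x)}
\newcommand{\phX}{\pi_1^{h}(\X,x)}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fl}{\mathbb{F}_{\ell}}
\newcommand{\x}{\times}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
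\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\let\:=\colon

\begin{document}

\title[Uniformization in Positive Characteristic]{Uniformization of Algebraic Stacks in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic $p$ every separated Deligne-Mumford
stack with affine moduli space is the quotient of an affine scheme by
a finite group. The stack may be singular and wild. Over an
algebraically closed field, the group can be chosen to depend only on
$p$, the dimension and the orders of the stabilizers. We also show that
the inertia groups can be read off from the fundamental group: its
finite subgroups are exactly the subgroups of their conjugates. All
three statements fail in characteristic zero.
\end{abstract}
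\maketitle

\section{Introduction}

In \cite{Noohi} Noohi equips the fundamental group of a connected
algebraic stack $\X$ with homomorphisms $\ox \: \phX \to \pX$, where
$\phX$ is the automorphism group of the geometric point $x$. He proves
that these maps control two basic questions. A Noetherian
Deligne-Mumford stack is {\em uniformizable}, that is, a quotient of an
algebraic space by a finite group, exactly when they are all injective.
The fundamental group of the moduli space is obtained by killing their
images. This leaves the problem of finding out what the maps $\ox$
actually are. For smooth complex curves it is solved in \cite{BN}. In
general an inertia group may well die in the fundamental group, even
for a smooth complex stack with affine moduli space.

The aim of this paper is to solve the problem in positive
characteristic, for all Deligne-Mumford stacks with affine moduli space.
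Let $\X$ be a separated Deligne-Mumford stack of finite type over a
Noetherian ring of characteristic $p$, and let $\Xm$ be its moduli
space. We impose no condition on the singularities of $\X$, or on the
orders of its stabilizers.

\begin{thm}\label{I1}
If $\Xm$ is affine, then $\X\cong[Y/G]$, where $Y$ is an affine scheme
and $G$ is a finite group. In particular, all the maps $\ox$ are
injective (see Theorem \ref{T:unif}).
\end{thm}

So the familiar presentation of $\X$ as a finite quotient, which exists
\'etale locally on $\Xm$, exists over {\em every} affine open subset.
One consequence is a Katz-Gabber theorem in all dimensions
(Theorem \ref{T:KG}). Our second result says that the maps $\ox$ are not
an additional structure at all, since their images can be found inside
the abstract profinite group.

\begin{thm}\label{I2}
If $\Xm$ is affine and connected, then the finite subgroups of $\pX$ are
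exactly the subgroups of the conjugates of the inertia groups. For every
finite group $H$, the conjugacy classes of homomorphisms $H\to\pX$
correspond to the connected components of the stack of points of $\X$
with an action of $H$ (see Theorem \ref{T:torsion}).
\end{thm}

The third result says that one group suffices.

\begin{thm}\label{I3}
Given $p$, $d$ and $e$, there is a finite group $G$ with the following
property. Suppose $\X$ is of finite type over an algebraically closed
field of characteristic $p$, has affine moduli space, has dimension at
most $d$, and has stabilizers of order at most $e$. Then $\X$ is the
quotient of an affine scheme by $G$ (see Theorem \ref{T:bound}).
\end{thm}

The closest earlier result is Achinger's theorem that connected affine
$\Fp$-schemes are $K(\pi,1)$ \cite{Ach}. It implies Theorem \ref{I1} when
$\X$ is a gerbe over $\Xm$. The difficulty in general is that the
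stabilizers jump. For smooth curves, Theorem \ref{I1} is closely related
to the local-to-global theorems of Harbater and Katz-Gabber
\cite{Har,Katz2}; see also \cite{KP}. The weaker property of being a
quotient by $\GL_n$ \cite{EHKV} was established for smooth stacks with
quasi-projective moduli space in \cite{KV,BHM}. A version of Noohi's
criterion for Nori's fundamental group is given in \cite{BB}.

The proof of Theorem \ref{I1} uses the classical description of covering
spaces by vector bundles with a Frobenius structure
\cite{Lang,Katz1,LS}. We construct such bundles by patching. The idea of
taking direct sums until the $K$-theoretic obstruction to patching
disappears is taken from Gabber's work on Brauer groups \cite{Gabber}.
What makes it work here is that, on an affine scheme, the Frobenius of a
suitable multiple of a regular representation is a {\em commutator}
(Proposition \ref{P:key}).

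The paper has two parts. Part one proves Theorem \ref{I1} and gives
applications and examples. Part two proves Theorems \ref{I2} and
\ref{I3}. It needs three deeper inputs: Achinger's theorem and the
Feit-Thompson theorem for the former, and a theorem of Matzri for the
latter.

\tableofcontents

\section{Review and Conventions}\label{S:review}

We fix a prime $p$. Unless we say otherwise, rings are $\Fp$-algebras,
and stacks are quasi-compact, quasi-separated Deligne-Mumford stacks
over $\Fp$. Sheaves are taken in the \'etale topology. Connected spaces
are non-empty. A {\em covering space} is a finite \'etale representable
surjection; we allow it to be disconnected. As in \cite{Noohi}, we call
$\phX=\Aut(x)$ the {\em hidden fundamental group} at $x$. If $\X$ lies
over $\Spec A$ and $C$ is an $A$-algebra, we write $\X_C$ for the base
change.

We say that $\X$ {\em has affine moduli space} if it is separated and of
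finite type over a Noetherian ring, and its Keel-Mori moduli space $\Xm$
is affine. We will use the following standard fact
(\cite{AV}, Lemma 2.2.3; \cite{Olsson}, Theorem 11.3.1): \'etale locally
on $\Xm$, the stack $\X$ is the quotient of a finite $\Xm$-scheme by a
finite group.

\begin{defn}
A stack is an {\sl affine quotient} if it is isomorphic to $[Y/G]$, where
$Y$ is an affine scheme and $G$ is a finite group.
\end{defn}

\begin{lem}\label{L:basic}
\begin{itemize}
\item[$\mathbf{i})$] A stack is an affine quotient if and only if it has
a covering space that is an affine scheme.
\item[$\mathbf{ii})$] A covering space of an affine quotient is an affine
scheme if all its hidden fundamental groups are trivial.
\end{itemize}
\end{lem}

\begin{proof}
Let $Z\to\X$ be a covering space with $Z$ affine. Replacing $Z$ by several
copies of its open and closed pieces, we may assume that it has constant
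degree $n\geq 1$. The orderings of the fibers form an $S_n$-torsor over
$\X$. This torsor is finite over $Z$, hence affine, which proves
$(\mathbf{i})$. A covering space of $[Y/G]$ has the form $[Y'/G]$ with $Y'$
finite \'etale over $Y$. In $(\mathbf{ii})$ the action on $Y'$ is free, so
$[Y'/G]$ is the affine scheme $Y'/G$.
\end{proof}

We also need {\em formal gluing} (\cite{Stacks}, Tag 05ES). Let $f\in A$,
and let $A\to B$ be a flat map with $A/fA\cong B/fB$. Then the category of
$A$-modules is equivalent to the category of triples consisting of an
$A_f$-module, a $B$-module and an isomorphism between them over $B_f$.
The hypotheses are stable under base change. Applying the statement to
the affine charts of a stack $\X$ over $A$, we see that quasi-coherent
sheaves on $\X$, and their morphisms, can be glued from $\X_{A_f}$ and
$\X_B$ along $\X_{B_f}$. Since $A\to A_f\x B$ is faithfully flat, vector
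bundles glue to vector bundles.

\part{Basic results}

\section{Frobenius Bundles}\label{S:F}

\begin{defn}
An {\sl $F$-bundle} on $\X$ is a vector bundle $\E$ of constant rank with
an additive map $\phi\:\E\to\E$ such that $\phi(sv)=s^p\phi(v)$, and such
that the induced linear map $F^*\E\to\E$ is an isomorphism. Here $F$ is
the absolute Frobenius.
\end{defn}

We can form direct sums, tensor products and pull-backs of $F$-bundles.
We can also push them forward along covering spaces $\pi$ of constant
degree, because $F^*\pi_*=\pi_*F^*$ when $\pi$ is finite \'etale. The
projection formula respects $\phi$.

Write $v^{(p)}$ for the entrywise $p$-th power of a vector or a matrix. For
an invertible matrix $a$, let $(\OO^r,a)$ be the $F$-bundle with
$\phi(v)=av^{(p)}$. We call $(\OO^r,1)$ {\em trivial}. An invertible
matrix $\theta$ defines an isomorphism
\begin{equation}\label{E:basis}
(\OO^r,a)\cong\big(\OO^r,\ \theta a(\theta^{(p)})^{-1}\big).
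\end{equation}

Let $\E$ be an $F$-bundle of rank $r$. The frames of $\E$ whose members are
fixed by $\phi$ form a closed substack $T(\E)$ of the frame bundle of
$\E$. For $\E=(\OO^r,a)$ it is defined by the equation
$\theta(\theta^{(p)})^{-1}=a$. By Lang's theorem \cite{Lang}, the map
$\theta\mapsto\theta(\theta^{(p)})^{-1}$ makes $\GL_r$ into a
$\GL_r(\Fp)$-torsor over itself. So $T(\E)\to\X$ is a
$\GL_r(\Fp)$-torsor, which we call the {\em Lang torsor} of $\E$.

In the other direction, let $G$ be a finite group of order $g$, and let
$\pi\:\Y\to\X$ be a $G$-torsor. Its {\em regular bundle} is
$\R=\pi_*\OO_{\Y}$, with $\phi(s)=s^p$. Since $\Y\x_{\X}\Y=\Y\x G$, we have
an isomorphism of $F$-bundles
\begin{equation}\label{E:square}
\R\otimes\R\cong\R^{\oplus g}.
\end{equation}
The Lang torsor of $\R^{\oplus n}$ is induced from $\Y$ along the embedding
$G\hookrightarrow\GL_{ng}(\Fp)$ given by $n$ copies of the regular
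representation.

\begin{lem}\label{L:frame}
If $\Y$ is an affine scheme and $n\geq 1$, then the frame bundle of
$\R^{\oplus n}$ is an affine scheme.
\end{lem}

\begin{proof}
It is the quotient of $\Y\x\GL_{ng}$ by the diagonal action of $G$, and
this action is free.
\end{proof}

\begin{defn}
For $F$-bundles $(\E,\phi)$ and $(\E',\phi')$, we write $\E\approx\E'$ if
there is an isomorphism of vector bundles $\alpha\:\E\to\E'$ such that
$\alpha^{-1}\phi'\alpha=u\phi$, where $u$ lies in the commutator subgroup
of the automorphism group of the vector bundle $\E$.
\end{defn}

This is an equivalence relation. It is preserved by direct sums and by
push-forward along covering spaces of constant degree, because these
operations induce homomorphisms of automorphism groups. The following
proposition is the key to the paper.

\begin{prop}\label{P:key}
Let $\R$ be the regular bundle of a $G$-torsor over an affine scheme $S$,
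and let $g=|G|$. Then there is an integer $N\geq 1$ such that
$\R^{\oplus N}\approx(\OO^{Ng},1)$. If $S$ is Noetherian of dimension at
most $d$, we can take $N=(d+1)^2g^{2d+1}$.
\end{prop}

\begin{proof}
The torsor comes from a finitely generated subring of $\OO(S)$, so it is
enough to prove the last statement.

We use two facts from \cite{Bass}, Chapters IV and IX. An element of rank
zero in $K_0(S)$ has vanishing $(d+1)$-st power, and a stably free bundle
of rank greater than $d$ is free. Let $\xi=[\R]-g\in K_0(S)$. By
(\ref{E:square}) we have $\xi^2=-g\xi$, so $(-g)^d\xi=\xi^{d+1}=0$. Set
$m=(d+1)g^d$ and $n=mg$. It follows that $\mathcal{P}=\R^{\oplus m}$ is
free of rank $n$ as a vector bundle. Write $\mathcal{P}=(\OO^n,c)$.

On $\OO^n\otimes\OO^n$ consider the commuting matrices $a=c\otimes 1$ and
$b=1\otimes c$. Then
$$\mathcal{P}^{\oplus n}=(\OO^{n^2},a),\qquad
\mathcal{P}\otimes\mathcal{P}=(\OO^{n^2},ab).$$
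By (\ref{E:square}), both of these $F$-bundles are isomorphic to
$\R^{\oplus N}$, where $N=gm^2$. So there is an invertible matrix $\theta$
with $\theta ab=a\theta^{(p)}$. We now apply the change of basis
(\ref{E:basis}) by this same $\theta$ to the {\em first} of the two
bundles. Its matrix becomes
$$\theta a(\theta^{(p)})^{-1}=\theta a\,b^{-1}a^{-1}\theta^{-1}a
=\theta b^{-1}\theta^{-1}a.$$
If $\sigma$ is the matrix that interchanges the two tensor factors, then
$b=\sigma a\sigma^{-1}$. So the new matrix is the commutator
$(\theta\sigma)a^{-1}(\theta\sigma)^{-1}a$.
\end{proof}

\begin{cor}\label{C:compare}
For $i=1,2$, let $\pi_i\:Y_i\to\X$ be a $G_i$-torsor with $Y_i$ an affine
scheme. Let $\R_i$ be its regular bundle and $g_i=|G_i|$. Then
$$\R_1^{\oplus Ng_2}\approx\R_2^{\oplus Ng_1}$$
for some $N\geq 1$. If the $Y_i$ are Noetherian of dimension at most $d$,
then $N$ can be chosen to depend only on $g_1$, $g_2$ and $d$.
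\end{cor}

\begin{proof}
The $F$-bundle $\pi_1^*\R_2$ is the regular bundle of a $G_2$-torsor over
$Y_1$. By Proposition \ref{P:key}, there is an $N_1$ such that
$(\pi_1^*\R_2)^{\oplus N}\approx(\OO^{Ng_2},1)$ for all multiples $N$ of
$N_1$. Pushing forward to $\X$, we obtain
$(\R_1\otimes\R_2)^{\oplus N}\approx\R_1^{\oplus Ng_2}$. In the same way,
$(\R_1\otimes\R_2)^{\oplus N}\approx\R_2^{\oplus Ng_1}$ for all multiples
of some $N_2$. Take $N=N_1N_2$.
\end{proof}

\section{Patching}\label{S:patch}

For an associative ring $\Lambda$, let $E_2(\Lambda)\subseteq\GL_2(\Lambda)$
be the subgroup generated by the elementary matrices
$e_{ij}(\lambda)=1+\lambda\epsilon_{ij}$, where $\{i,j\}=\{1,2\}$ and
$\epsilon_{ij}$ is a matrix unit. The next two lemmas are standard
devices of algebraic $K$-theory. The first is due to Whitehead.

\begin{lem}\label{L:White}
If $u$ is in the commutator subgroup of $\Lambda^{\x}$, then
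$\diag(u,u)\in E_2(\Lambda)$.
\end{lem}

\begin{proof}
For a unit $c$, put $w(c)=e_{12}(c)e_{21}(-c^{-1})e_{12}(c)$. Then
$\diag(c,c^{-1})=w(c)w(-1)$ is in $E_2(\Lambda)$. Hence so is
$$\diag(cc'c^{-1}c'^{-1},1)=\diag(c,c^{-1})\diag(c',c'^{-1})
\diag((c'c)^{-1},c'c).$$
Finally, $\diag(u,u)=\diag(u^2,1)\diag(u^{-1},u)$.
\end{proof}

For the rest of this section, fix $f\in A$ and a flat map $A\to B$ with
$A/fA\cong B/fB$.

\begin{lem}\label{L:factor}
Let $\Lambda$ be an associative $A$-algebra. Set $\Lambda_1=\Lambda\otimes_AA_f$,
$\Lambda_2=\Lambda\otimes_AB$ and $\Lambda_{12}=\Lambda\otimes_AB_f$. Then
every element of $E_2(\Lambda_{12})$ can be written as $w_2w_1$, where
$w_i$ comes from $\GL_2(\Lambda_i)$.
\end{lem}

\begin{proof}
It is enough to show that the set of such products is stable under right
multiplication by every $e_{ij}(\lambda)$, $\lambda\in\Lambda_{12}$. Let
$w_2w_1$ be such a product. Choose $s\geq 0$ and $2\x 2$ matrices
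$\gamma,\gamma'$ over $\Lambda$ with $w_1=\gamma/f^s$ and
$w_1^{-1}=\gamma'/f^s$. After increasing $s$, we may assume that
$\gamma'\gamma=f^{2s}$ holds over $\Lambda$.

Since $B=A+f^kB$ for all $k$, we can write $\lambda=f^{2s}\mu+\nu$ with
$\mu\in\Lambda_2$ and $\nu\in\Lambda_1$. Then
$$w_2w_1e_{ij}(\lambda)
=w_2\big(1+\gamma\,\mu\epsilon_{ij}\,\gamma'\big)\cdot w_1e_{ij}(\nu).$$
The matrix $\gamma\mu\epsilon_{ij}\gamma'$ is defined over $\Lambda_2$. Its
square is zero, because $\gamma'\gamma$ is central and $\epsilon_{ij}^2=0$.
So the factor in parentheses comes from $\GL_2(\Lambda_2)$.
\end{proof}

\begin{prop}\label{P:patch}
Let $\X$ be a stack over $A$. Assume that $\X_{A_f}\cong[Y_1/G_1]$ and
$\X_B\cong[Y_2/G_2]$, with $Y_i$ affine and $G_i$ finite. Then
$\X\cong[Y/\GL_r(\Fp)]$ for some $r$ and some affine scheme $Y$. If the
base changes of $Y_1$ and $Y_2$ to $B_f$ are Noetherian of dimension at
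most $d$, then $r$ can be chosen to depend only on $|G_1|$, $|G_2|$ and $d$.
\end{prop}

\begin{proof}
Put $\X_1=\X_{A_f}$, $\X_2=\X_B$ and $\X_{12}=\X_{B_f}$. Let $\R_i$ be the
regular bundle of $Y_i\to\X_i$, and let $g_i=|G_i|$. The restrictions of
the two torsors to $\X_{12}$ are affine schemes. So, by Corollary
\ref{C:compare}, there is an $N$ such that
$$(\E_1,\phi_1)=\R_1^{\oplus Ng_2}\quad\text{and}\quad
(\E_2,\phi_2)=\R_2^{\oplus Ng_1}$$
satisfy $\E_1\approx\E_2$ on $\X_{12}$. Use the isomorphism $\alpha$ in
the definition of $\approx$ to glue $\E_1$ and $\E_2$ to a vector bundle
$\E$ on $\X$. Let $\Lambda=\End(\E)$. By flat base change, the endomorphism
rings of $\E$ over $\X_1$, $\X_2$ and $\X_{12}$ are the rings $\Lambda_1$,
$\Lambda_2$ and $\Lambda_{12}$ of Lemma \ref{L:factor}. On $\X_{12}$ we have
$\phi_2=u\phi_1$, with $u$ in the commutator subgroup of $\Lambda_{12}^{\x}$.

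By Lemmas \ref{L:White} and \ref{L:factor}, we can write
$\diag(u,u)=w_2w_1$, where $w_i$ is an automorphism of $\E^{\oplus 2}$ over
$\X_i$. Therefore
$$w_2^{-1}\circ\phi_2^{\oplus 2}=w_1\circ\phi_1^{\oplus 2}
\quad\text{on }\X_{12}.$$
The linearizations of these two maps glue, and make $\E^{\oplus 2}$ into an
$F$-bundle on $\X$ of rank $r=2Ng_1g_2$. Let $Y\to\X$ be its Lang torsor.

We have changed the Frobenius structure over $\X_i$, but not the vector
bundle. So the restriction of $Y$ to $\X_i$ is closed in the frame bundle of
a multiple of $\R_i$, which is an affine scheme by Lemma \ref{L:frame}. Thus
$Y$ becomes an affine scheme after the faithfully flat base change
$A\to A_f\x B$. By descent, $Y$ is an affine scheme.
\end{proof}

\section{Uniformization of stacks with affine moduli space}\label{S:unif}

The main step is the following local-to-global principle. It needs no
Noetherian hypothesis, and $\Spec A$ need not be the moduli space.

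\begin{thm}\label{T:local}
Let $\X$ be a stack over an $\Fp$-algebra $A$, and let $A\to B$ be \'etale
and faithfully flat. If $\X_B$ is an affine quotient, then so is $\X$.
\end{thm}

Call an $A$-algebra $C$ {\em good} if $\X_C$ is an affine quotient. We have
the following rules.

\begin{itemize}
\item[$\mathbf{G1.}$] An algebra over a good algebra is good.
\item[$\mathbf{G2.}$] If $C\to C'$ is finite, \'etale and faithfully flat,
and $C'$ is good, then $C$ is good (Lemma \ref{L:basic}).
\item[$\mathbf{G3.}$] If $f\in C$ and $C\to C'$ is flat with
$C/fC\cong C'/fC'$, and if $C_f$ and $C'$ are good, then $C$ is good
(Proposition \ref{P:patch}).
\end{itemize}

The rest of the proof is formal. It is a variant of the d\'evissages in
\cite{Rydh} and \cite{AHW}.

\begin{lem}\label{L:hensel}
Let $C$ be an $A$-algebra, and let $f_1,\dots,f_m\in C$ be such that every
$C_{f_j}$ is good. If there is an $A$-algebra map $D\to C/(f_1,\dots,f_m)$
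with $D$ good and \'etale over $A$, then $C$ is good.
\end{lem}

\begin{proof}
We use induction on $m$. The case $m=0$ is $\mathbf{G1}$. For $m>0$, let
$C'$ be the henselization of $C$ along $(f_m)$. The ring
$C'/(f_1,\dots,f_{m-1})$ is henselian along $(f_m)$, and its quotient by
$f_m$ is $C/(f_1,\dots,f_m)$. Since $D$ is \'etale, the given map lifts to
$D\to C'/(f_1,\dots,f_{m-1})$. Every $C'_{f_j}$ is good by $\mathbf{G1}$, so
$C'$ is good by induction. Now apply $\mathbf{G3}$ with $f=f_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Let $J\subseteq A$ be the ideal generated by all $f$ for which $A_f$ is
good. If $J=A$, then finitely many such elements generate the unit ideal,
and Lemma \ref{L:hensel}, with $C=A$ and $D=B$, shows that $A$ is good.

Assume now that $Z=\Spec A/J$ is non-empty. Let $V=\Spec B$, and let
$e\geq 1$ be the largest number of points in a geometric fiber of $V$ over
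$Z$. Inside the $e$-fold fiber product of $V$ over $A$, let $W$ be the open
and closed subscheme of tuples with distinct entries. The group $S_e$ acts
freely on $W$. Write $W/S_e=\Spec D$. Then $D$ is \'etale over $A$, and it
is good by $\mathbf{G1}$ and $\mathbf{G2}$.

The \'etale map $\Spec D/JD\to Z$ has non-empty source, and has at most one
point in each geometric fiber. So it is an open immersion. Choose $f\in A$
such that $\Spec (A/J)_f$ is non-empty and contained in its image. We obtain
an $A$-algebra map $D\to A_f/JA_f$. As $D$ is finitely presented, this map
lifts to $A_f/(f_1,\dots,f_m)$ for finitely many $f_j\in A$ with $A_{f_j}$
good. By Lemma \ref{L:hensel}, $A_f$ is good. Hence $f\in J$, which
contradicts the choice of $f$.
\end{proof}

\begin{thm}\label{T:unif}
Let $\X$ be a separated Deligne-Mumford stack of finite type over a
Noetherian $\Fp$-algebra. Then $\X$ is an affine quotient if and only if
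$\Xm$ is affine. In this case, if $\X$ is connected, $\ox$ is injective for
every geometric point $x$.
\end{thm}

\begin{proof}
The moduli space of $[\Spec R/G]$ is $\Spec R^G$. Conversely, suppose
$\Xm=\Spec A$. By the local structure theorem recalled in Section
\ref{S:review} and by Lemma \ref{L:basic}, there is an \'etale faithfully
flat $A$-algebra $B$ such that $\X_B$ is an affine quotient. Now apply
Theorem \ref{T:local}. Finally, if $\X=[Y/G]$, the composite
$\phX\to\pX\to G$ is the inclusion of a stabilizer subgroup.
\end{proof}

Achinger's theorem (\cite{Ach}, Theorem 1.1.1) states that, for a connected
affine $\Fp$-scheme $Y$ and a locally constant sheaf $\mathcal{F}$ of finite
abelian groups, the maps $H^i(\pi_1(Y,y),\mathcal{F}_y)\to H^i(Y,\mathcal{F})$
are isomorphisms. It now extends to stacks.

\begin{cor}
Let $\X$ be a connected stack with affine moduli space. Then
$H^i(\pX,\mathcal{F}_x)\cong H^i(\X,\mathcal{F})$ for all $i$ and all
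locally constant sheaves $\mathcal{F}$ of finite abelian groups.
\end{cor}

\begin{proof}
Choose a connected Galois covering space $Y\to\X$ with $Y$ affine. Compare
the Hochschild-Serre spectral sequences of $Y\to\X$ and of
$\pi_1(Y)\subseteq\pi_1(\X)$.
\end{proof}

\begin{rem}
Let $\X$ be an Artin stack of finite type over a field of characteristic $p$
with an affine adequate moduli space, for instance the quotient of an affine
variety by a reductive group. In the preprint \cite{Landi}, Landi constructs
a morphism $\X\to\X_{DM}$ that is universal among morphisms to
Deligne-Mumford stacks with affine diagonal. The stack $\X_{DM}$ has finite
inertia and the same moduli space as $\X$, and it is of finite type by
\cite{Alper}. The two stacks have the same covering spaces, by the universal
property. So, granting \cite{Landi}, Theorem \ref{T:unif} identifies the
kernel of $\ox$ with the kernel of $\phX\to\pi_1^h(\X_{DM},x)$. We will not
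use this.
\end{rem}

\section{Application}\label{S:application}

Theorem \ref{T:unif} applies over each affine open subset of an arbitrary
moduli space. For instance, a proper Deligne-Mumford stack with projective
moduli space, over a field of characteristic $p$, becomes uniformizable once
we remove any ample divisor.

In this section we give an application whose statement is about schemes. It
says that ramification which is given near a closed subset of an affine
variety is realized {\em exactly} by a global Galois cover, with no further
branching.

\begin{thm}\label{T:KG}
Let $M$ be an affine scheme of finite type over a field of characteristic
$p$, and let $Z\subset M$ be closed. Let $M'\to M$ be an affine \'etale
morphism that is an isomorphism over $Z$. Let $T$ be a finite $M'$-scheme
with an action of a finite group $G$, such that $T/G=M'$ and $T$ is a
$G$-torsor over $M'\backslash Z$. Then there is a finite $M$-scheme $Y$ with
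an action of a finite group $\Gamma$, such that:
\begin{itemize}
\item[$\mathbf{i})$] $Y/\Gamma=M$, and $Y$ is a $\Gamma$-torsor over
$M\backslash Z$.
\item[$\mathbf{ii})$] $[Y/\Gamma]\x_MM'\cong[T/G]$. In particular,
$Y\x_MM'$ and $T$ have a common covering space over $M'$.
\end{itemize}
\end{thm}

\begin{proof}
The map $[T/G]\to M'$ is an isomorphism away from $Z$. So $[T/G]$ and
$M\backslash Z$ glue along $M'\backslash Z$ to a stack $\X$ over $M$, with
$\X\x_MM'=[T/G]$ (\cite{Rydh}, Theorem C). \'Etale locally on $M$ this stack
is an affine quotient. By Theorem \ref{T:local}, $\X=[Y/\Gamma]$ with $Y$
affine. The remaining assertions are \'etale local on $M$, and they are
clear over $M'$ and over $M\backslash Z$. The common covering space is
$Y\x_{\X}T$.
\end{proof}

\begin{cor}\label{C:local}
Let $M$ be a connected normal affine variety of positive dimension over an
algebraically closed field of characteristic $p$. Let $m\in M$ be a closed
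point, and let $U$ be the punctured spectrum of the henselization
$\OO^h_{M,m}$. Then $\pi_1(U)\to\pi_1(M\backslash\{m\})$ is injective.
\end{cor}

\begin{proof}
Take a connected Galois covering space of $U$ with group $G$, and let $T^h$
be the normalization of $\Spec\OO^h_{M,m}$ in it. It spreads out to a scheme
$T\to M'$ as in Theorem \ref{T:KG}, with $Z=\{m\}$. Let $Y$ and $\Gamma$ be
given by the theorem. Since $T^h$ is strictly henselian,
$\pi_1([T^h/G])=G$. So the restriction of the $\Gamma$-torsor $Y$ to
$[T^h/G]$ is induced by a homomorphism $G\to\Gamma$. This homomorphism is
injective, because $G$ is the stabilizer of the closed point and $Y$ is a
scheme. Hence the kernel of $\pi_1(U)\to\pi_1(M\backslash\{m\})$ maps
trivially to every finite quotient $G$ of $\pi_1(U)$.
\end{proof}

For curves this is a form of the Katz-Gabber theorem \cite{Katz2}.

\section{Some examples}\label{S:examples}

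\begin{ex}{\em The moduli space has to be affine.}
Let $n\geq 2$ be prime to $p$. Over an algebraically closed field, the
weighted projective line $\mathcal{P}(1,n)$ is simply connected
(\cite{Noohi}, Section 9), and it has a point with stabilizer $\mu_n$.
\end{ex}

\begin{ex}\label{E:SL2}{\em The characteristic has to be positive.}
Let $k$ be algebraically closed, with $n\geq 2$ invertible in $k$. Let
$\mathbb{G}_m$ act on $\SL_2=\{ad-bc=1\}$, with weights $1,-n,n,-1$ on
$a,b,c,d$, and set $\X_n=[\SL_2/\mathbb{G}_m]$. The pair $(a,c)$ makes $\X_n$
an affine line bundle over $\mathcal{P}(1,n)$. So $\X_n$ is a smooth
separated Deligne-Mumford stack. Its moduli space is an affine surface. The
only point with non-trivial stabilizer is the orbit $a=d=0$, where the
stabilizer is $\mu_n$.

A connected covering space of $\X_n$ stays connected on $\SL_2$, because
$\mathbb{G}_m$ is connected. It also stays connected on $\mathbb{A}^3$,
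because $(x,y,z)\mapsto e_{12}(x)e_{21}(y)e_{12}(z)$ is a birational morphism
$\mathbb{A}^3\to\SL_2$. So in characteristic zero $\X_n$ is simply connected,
and Theorems \ref{I1}, \ref{I2} and \ref{I3} all fail. By purity, Corollary
\ref{C:local} fails too, at the singular point of the moduli space. In
characteristic $p$ we see that every non-trivial finite quotient of
$\pi_1(\X_n)$ has order divisible by $p$. In particular, the group in Theorem
\ref{I3} has to depend on $p$.
\end{ex}

\begin{ex}{\em Example \ref{E:SL2} in characteristic $p\equiv 1 \pmod n$.}
Here we can see the uniformization. Write $p-1=q=nt$. Let $L$ be the line
bundle of weight one on $\X_n$. Two sections of $L^i$ and $L^j$ with no
common zero give an exact Koszul complex. It splits, since $\mathbb{G}_m$ is
linearly reductive, so $L^i\oplus L^j\cong\OO\oplus L^{i+j}$. The pairs
$(a,c^t)$, $(d,b^t)$ and $(a^q,b^t)$ give
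$$L\oplus L^q\cong\OO\oplus L^p,\qquad
L^{-1}\oplus L^{-q}\cong\OO\oplus L^{-p},\qquad
L^q\oplus L^{-q}\cong\OO^2.$$
Hence $\E=L\oplus L^{-1}\oplus\OO^2$ satisfies $F^*\E\cong\E$. The stabilizers
act faithfully on $\E$, so its Lang torsor presents $\X_n$ as the quotient of
a smooth affine surface by $\GL_4(\Fp)$.
\end{ex}

\begin{ex}{\em Finite inertia is not enough.}
Let $p=2$, and consider the group scheme $G=\{y^2=xy\}$ over the $x$-line from
\cite{Noohi}, Section 5. The Artin stack $BG$ has finite inertia and affine
moduli space. The scheme $G$ is connected, so it acts trivially on every
covering space of the line. Therefore all the maps $\ox$ are trivial, although
the hidden fundamental groups away from the origin have order two.
\end{ex}

\part{Further results}

In Part one we saw that the inertia groups embed in the fundamental group. We
now determine their images, and then bound the size of the uniformization.
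The first task rests on the observation that the universal cover of an affine
scheme in characteristic $p$ behaves like a tree.

\section{Some Topology of the Universal Cover}\label{S:tree}

\begin{defn}
An affine $\Fp$-scheme is {\sl split} if each of its covering spaces has a
section.
\end{defn}

By the construction in Lemma \ref{L:basic}, it is the same to ask that all
torsors under finite groups be trivial.

\begin{prop}\label{P:acyclic}
Let $S$ be split, and let $Z\subseteq S$ be a closed subscheme. Then $Z$ is
split, and $H^i(Z,\Fl)=0$ for all $i>0$ and all primes $\ell$.
\end{prop}

The first assertion is essentially the statement that closed immersions of
affine $\Fp$-schemes are injective on fundamental groups. We make no claim of
novelty for it.

\begin{proof}
Let $T\to Z$ be a $G$-torsor with regular bundle $\R$. By Proposition
\ref{P:key} and Lemma \ref{L:White}, we have
$\R^{\oplus 2N}\cong(\OO^{2n},w)$ for some $N$ and $n$, where
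$w\in E_2(M_n(\OO(Z)))$. Elementary matrices lift from $Z$ to $S$. So this
$F$-bundle extends to $S$, and its Lang torsor is therefore trivial. It
follows that $T$ is an open and closed subscheme of $Z\x\GL_{2n}(\Fp)$. Since
$T$ surjects onto $Z$, it has a section over each member of a finite
partition of $Z$ into open and closed subsets. So $Z$ is split.

A class in $H^i(Z,\Fl)$ comes from an affine scheme $Z_0$ of finite type over
$\Fp$. If $i>0$, Achinger's theorem shows that it dies on a covering space of
$Z_0$. The pull-back of this covering space to $Z$ has a section, so the class
is zero.
\end{proof}

\begin{lem}\label{L:Helly}
Let $S$ be split, and let $Z_1,\dots,Z_m$ be connected closed subsets, any two
of which meet. Then $Z_1\cap\dots\cap Z_m$ is connected; in particular, it is
non-empty.
\end{lem}

\begin{proof}
For $m=2$, use the Mayer-Vietoris sequence with coefficients in $\mathbb{F}_2$,
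$$H^0(Z_1)\oplus H^0(Z_2)\to H^0(Z_1\cap Z_2)\to H^1(Z_1\cup Z_2)=0.$$
It shows that every locally constant function on $Z_1\cap Z_2$ is constant.

Let $m>2$ and $i,j<m$. The set $Z_i\cup Z_j$ is connected, so
$Z_m\cap(Z_i\cup Z_j)$ is connected by the case $m=2$. Hence the connected
closed sets $Z_m\cap Z_i$ and $Z_m\cap Z_j$ meet. Apply induction to the $m-1$
sets $Z_m\cap Z_i$.
\end{proof}

If a finite group $H$ acts on an affine scheme $S$, we write $S^H$ for the
closed subscheme of fixed points. Its ideal is generated by the functions
$h(s)-s$. The next lemma is the usual localization argument of Smith theory.

\begin{lem}\label{L:Smith}
Let a group $C$ of prime order $\ell$ act on a connected split scheme $S$.
Then $S^C$ is connected.
\end{lem}

\begin{proof}
Write $H^*_C$ for equivariant cohomology, with coefficients in $\Fl$ unless
others are indicated. Let $\beta$ be a generator of $H^2(C,\Fl)$.

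First let $S_0$ be any affine scheme of finite type over $\Fp$ with an action
of $C$. Let $j$ be the inclusion of the complement of $S_0^C$, and let
$q\:S_0\to S_0/C$ be the quotient map. The action is free away from $S_0^C$,
so the stalks of $q_*j_!\Fl$ are free $\Fl[C]$-modules. Therefore
$$H^*_C(S_0,j_!\Fl)=H^*\big(S_0/C,(q_*j_!\Fl)^C\big),$$
and this vanishes in large degrees. So $H^*_C(S_0)\to H^*_C(S_0^C)$ becomes an
isomorphism after inverting $\beta$.

The scheme $S$ is a cofiltered limit of such schemes $S_0$, and $S^C$ is the
limit of their fixed subschemes. Hence
$H^*_C(S)[\beta^{-1}]\cong H^*_C(S^C)[\beta^{-1}]$. By Proposition
\ref{P:acyclic},
$$H^*_C(S)=H^*(C,\Fl),\qquad H^*_C(S^C)=H^*(C,\Fl)\otimes H^0(S^C,\Fl).$$
Each $H^i(C,\Fl)$ is one-dimensional, and multiplication by $\beta$ is
bijective from degree $i$ to degree $i+2$. So $H^0(S^C,\Fl)$ is
one-dimensional.
\end{proof}

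Smith theory by itself only treats groups of prime power order. Here it
applies to all finite groups, because {\em every} closed subset of $S$ is
acyclic. The last step below is modeled on the fixed point criteria for groups
acting on trees \cite{Serre}.

\begin{thm}\label{T:fixed}
Let a finite group $H$ act on a connected split scheme $S$. Then $S^H$ is
connected; in particular, it is non-empty.
\end{thm}

\begin{proof}
We use induction on $|H|$, the trivial group being clear. Suppose $H$ has a
normal subgroup $K\neq 1,H$. Then $S^K$ is connected by induction, and split by
Proposition \ref{P:acyclic}. Apply induction again to the action of $H/K$ on
$S^K$. If $H$ has prime order, use Lemma \ref{L:Smith}.

There remains the case where $H$ is non-abelian and simple. By the
Feit-Thompson theorem \cite{FT} its order is even, so it is generated by its
involutions $s_1,\dots,s_m$. Any two of these generate a cyclic or dihedral
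group, which is a proper subgroup of $H$. By induction, the closed sets
$S^{s_i}$ are connected and meet pairwise. Their intersection is $S^H$, and it
is connected by Lemma \ref{L:Helly}.
\end{proof}

\section{Finite Subgroups of the Fundamental Group}\label{S:torsion}

Let $\X$ be a connected stack with affine moduli space, and put $\Pi=\pX$. For
an open normal subgroup $U\subseteq\Pi$, let $Y_U$ be the corresponding pointed
Galois covering space. By Theorem \ref{T:unif}, $Y_U$ is an affine scheme for
all sufficiently small $U$, and we consider only these. The universal cover
$\Xt=\varprojlim Y_U$ is a connected split affine scheme with an action of
$\Pi$. A geometric point $\tilde{y}$ of $\Xt$ above a geometric point $y$ of
$\X$ determines an isomorphism $\pi_1(\X,y)\cong\Pi$. Under this isomorphism,
$\oy$ maps $\pi_1^h(\X,y)$ isomorphically onto the stabilizer of $\tilde{y}$.

For a finite group $H$, let $\I_H$ be the stack of pairs $(y,\rho)$, where $y$
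is an object of $\X$ and $\rho\:H\to\Aut(y)$ is a homomorphism. If $\X=[Y/G]$,
then
\begin{equation}\label{E:I}
\I_H=\Big[\coprod_{\sigma\in\Hom(H,G)}Y^{\sigma(H)}\Big/G\Big],
\end{equation}
where $G$ acts on $\Hom(H,G)$ by conjugation. In particular, $\I_H$ is finite
over $\X$, and has finitely many connected components. A geometric point
$(y,\rho)$ of $\I_H$ gives a homomorphism $\oy\circ\rho\:H\to\Pi$, which is
well-defined up to conjugation.

\begin{thm}\label{T:torsion}
Let $\X$ be a connected stack with affine moduli space, and let $H$ be a finite
group.
\begin{itemize}
\item[$\mathbf{i})$] The rule $(y,\rho)\mapsto\oy\circ\rho$ induces a bijection
from $\pi_0(\I_H)$ to the set of conjugacy classes of homomorphisms $H\to\Pi$.
\item[$\mathbf{ii})$] The fundamental group of the component that corresponds
to $\sigma\:H\to\Pi$ is the centralizer of $\sigma(H)$ in $\Pi$.
\end{itemize}
\end{thm}

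\begin{proof}
By (\ref{E:I}) for $Y=Y_U$, the conjugacy class of $\oy\circ\rho$ modulo $U$ is
constant on each component of $\I_H$. Two homomorphisms $H\to\Pi$ that are
conjugate modulo every $U$ are conjugate, since $\Pi$ is compact. So the map in
$(\mathbf{i})$ is well-defined.

Fix $\sigma\:H\to\Pi$. There is a natural morphism $\Xt^{\sigma(H)}\to\I_H$. Its
image consists exactly of the points $(y,\rho)$ for which $\oy\circ\rho$ is
conjugate to $\sigma$. By Theorem \ref{T:fixed}, this image is non-empty and
connected. It is a union of components, so it is a single component
$\I_{\sigma}$. This proves $(\mathbf{i})$.

Let $C_U$ be the centralizer of the image of $\sigma$ in $\Pi/U$. If $U$ is
small enough, the finitely many conjugacy classes in $(\mathbf{i})$ stay distinct
modulo $U$. Then (\ref{E:I}) gives $\I_{\sigma}=[Y_U^{\sigma(H)}/C_U]$. In the
limit, $\Xt^{\sigma(H)}\to\I_{\sigma}$ is a torsor under $\varprojlim C_U$, which
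is the centralizer of $\sigma(H)$ in $\Pi$. The total space is connected, and it
is split by Proposition \ref{P:acyclic}. So it is the universal cover of
$\I_{\sigma}$, which proves $(\mathbf{ii})$.
\end{proof}

\begin{cor}\label{C:torsion}
Let $\X$ be a connected stack with affine moduli space.
\begin{itemize}
\item[$\mathbf{i})$] The finite subgroups of $\Pi$ are exactly the subgroups of
the conjugates of the groups $\oy(\pi_1^h(\X,y))$. They fall into finitely many
conjugacy classes.
\item[$\mathbf{ii})$] The group $\pi_1(\Xm)$ is the quotient of $\Pi$ by the
closed subgroup generated by the elements of finite order.
\item[$\mathbf{iii})$] The stack $\X$ is a scheme if and only if $\Pi$ is
torsion-free.
\end{itemize}
\end{cor}

\begin{proof}
The first assertion of $(\mathbf{i})$ is immediate from the theorem. If
$\X=[Y/G]$, every finite subgroup of $\Pi$ thus embeds in $G$, so only finitely
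many groups $H$ have to be considered. This gives the second assertion. Part
$(\mathbf{ii})$ follows from $(\mathbf{i})$ and \cite{Noohi}, Theorem 7.11. Part
$(\mathbf{iii})$ follows from $(\mathbf{i})$, the injectivity of the maps $\oy$,
and Lemma \ref{L:basic}.
\end{proof}

As a special case we obtain a ``section conjecture'' for finite group actions,
valid in every dimension. Compare \cite{Pal} for actions on complex curves.

\begin{cor}
Let $Y$ be a connected affine scheme of finite type over a Noetherian
$\Fp$-algebra, and let a finite group $G$ act on $Y$ over this ring. Then the
connected components of $Y^G$ are in bijection with the $\pi_1(Y)$-conjugacy
classes of sections of
$$1\to\pi_1(Y)\to\pi_1([Y/G])\to G\to 1.$$
In particular, $G$ has a fixed point if and only if this sequence splits.
\end{cor}

\begin{proof}
Apply Theorem \ref{T:torsion} to $\X=[Y/G]$ and $H=G$. Let $Z(G)$ be the center.
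The part of (\ref{E:I}) where $\sigma$ is an inner automorphism is $[Y^G/Z(G)]$,
with the trivial action. Its components therefore correspond to the sections, up
to conjugation by the preimage of $Z(G)$. For a section $s$, this preimage is
$\pi_1(Y)\,s(Z(G))$, and $s(Z(G))$ centralizes $s(G)$.
\end{proof}

\section{A Boundedness Theorem}\label{S:bound}

In this section $k$ is an algebraically closed field of characteristic $p$.

\begin{thm}\label{T:bound}
There is an integer $r=r(p,d,e)$, independent of $k$, with the following
property. Let $\X$ be a stack of finite type over $k$ with affine moduli space.
Assume that $\dim\X\leq d$, and that all hidden fundamental groups have order at
most $e$. Then $\X\cong[Y/\GL_r(\Fp)]$ for some affine scheme $Y$.
\end{thm}

We first treat generic points. Let $K$ be a field of transcendence degree at most
$d$ over $k$, and let $\ell\neq p$ be a prime. Then $K$ is a $C_d$ field, by Tsen
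and Lang. By Matzri's theorem (\cite{Matzri}, Theorem 4.4), every class in
$H^2(K,\Fl)\cong\operatorname{Br}(K)[\ell]$ is a sum of at most $\ell^d$ symbols.
So it dies in a separable extension of degree at most $\ell^{\ell^d}$. The same
conclusion holds for $\ell=p$, because $H^2(K,\Fp)=0$.

\begin{lem}\label{L:generic}
There is an integer $c=c(d,e)$ with the following property. Let $K$ be as above,
and let $1\to I\to P\to\Gal_K\to 1$ be an extension of profinite groups with
$|I|\leq e$. Then $P$ has an open subgroup of index at most $c$ that meets $I$
trivially.
\end{lem}

\begin{proof}
An open subgroup $P'\subseteq P$ is an extension of the same kind, with kernel
$P'\cap I$. Replacing $P$ by the centralizer of $I$, which has index at most $e!$,
we may assume that $I$ is central. If $I\neq 1$, choose a subgroup $I'\subset I$
of prime index $\ell$. The central extension $P/I'$ of $\Gal_K$ splits over a
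separable extension of degree at most $\ell^{\ell^d}$. The preimage of a splitting
is an open subgroup $P'\subseteq P$ of index at most $\ell^{\ell^d+1}$, with
$P'\cap I=I'$. Repeat this at most $e$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bound}]
We use induction on $d$, starting with the empty stack. By Theorem \ref{T:unif},
we can write $\X=[\Spec R/\Gamma]$ for some finite group $\Gamma$, over which we
have no control. Let $A=R^{\Gamma}$, so $R$ is finite over $A$. We will use the
following observation twice. If $C$ is an $A$-algebra and $\Y\to\X_C$ is a
covering space, then the points of $\Y$ with non-trivial stabilizer have closed
image in $\Spec C$. Indeed, $\Y=[\Spec R'/\Gamma]$ with $R'$ finite over $C$, and
fixed loci are closed.

Let $Q$ be the localization of $A$ at the elements that lie in no minimal prime.
It is Artinian. The reduction of $\X_Q$ is a finite disjoint union of stacks
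$[\Spec L/D]$, where $L$ is a field and $D\subseteq\Gamma$. The fundamental group
of such a stack is an extension of $\Gal_K$, with $K=L^D$, by the hidden
fundamental group $I$. By Lemma \ref{L:generic}, it has a homomorphism to the
symmetric group $S_c$ that is injective on $I$. So the reduction of $\X_Q$ has an
$S_c$-torsor whose total space has trivial stabilizers.

This torsor extends uniquely to $\X_Q$, and then spreads out to $\X_{A_f}$ for
some $f\in A$ that lies in no minimal prime. By the observation, we can choose $f$
so that the total space $Y_1$ still has trivial stabilizers. By Lemma
\ref{L:basic}, $Y_1$ is affine.

The stack $\X_{A/f}=[\Spec (R/fR)/\Gamma]$ has affine moduli space and dimension at
most $d-1$. By induction, it has a torsor with trivial stabilizers under
$G_2=\GL_{r(p,d-1,e)}(\Fp)$. Let $B$ be the $f$-adic completion of $A$. The ring
$R\otimes_AB$ is $f$-adically complete, so its finite \'etale algebras are
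equivalent to those of $R/fR$, compatibly with $\Gamma$. Hence our torsor lifts to
a $G_2$-torsor $Y_2\to\X_B$. The points of $Y_2$ with non-trivial stabilizer have
closed image in $\Spec B$, and this image does not meet $\Spec B/fB$. So it is
empty, and $Y_2$ is affine by Lemma \ref{L:basic}.

The base changes of $Y_1$ and $Y_2$ to $B_f$ are finite over $B_f$, which is
Noetherian of dimension at most $d$. By Proposition \ref{P:patch},
$\X\cong[Y/\GL_r(\Fp)]$ with $Y$ affine, where $r$ depends only on $c!$, $|G_2|$
and $d$.
\end{proof}

\end{document}
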